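\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\CC{{\mathbb C}}
\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\PP{{\mathbb P}}
\def\FF{{\mathbb F}}
\def\Aff{{\mathbb A}}
\def\cO{{\mathcal O}}
\def\cL{{\mathcal L}}
\def\CH{\operatorname{CH}}

\title{Hypersurfaces with a decomposition of the diagonal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A very general complex hypersurface of degree $d\geq 4$ has no decomposition of the diagonal. We show that in every degree $d$ and every dimension $n\geq 2d-2$ some smooth complex hypersurfaces do have one. For quartics, dimension $4$ suffices. We also construct smooth hypersurfaces whose small Chow groups equal $\ZZ$ over every field extension, and whose integral middle cohomology has strong coniveau growing linearly with the dimension. In positive characteristic we obtain decompositions of the diagonal in the whole Fano range.
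\end{abstract}

\maketitle

\section{Introduction}

A smooth projective variety $X$ of dimension $n$ over an algebraically closed field has a \emph{decomposition of the diagonal} if
$$[\Delta_X]=[X\times o]+\Gamma\quad\text{in }\CH_n(X\times X),$$
where $o\in X$ is a point and no component of the cycle $\Gamma$ dominates the first factor. Stably rational varieties have this property, and it forces the known cycle-theoretic obstructions to stable rationality to vanish. Over $\CC$, these include all unramified cohomology groups in positive degree \cite{CV}. They also include the groups $N^1H^l(X,A)/\widetilde N^1H^l(X,A)$, introduced by Benoist and Ottem to compare coniveau with strong coniveau \cite[Propositions 2.4 and 2.6]{BO}.

Since the work of Voisin \cite{V2}, ruling out such a decomposition has been the main way to prove that a hypersurface is not stably rational \cite{CP1,To,Sc}. Hotchkiss \cite{Ho} and B\"ohning, von Bothmer, Pirutka and Zhang \cite{BBPZ} have recently shown that a very general hypersurface of degree $d\geq 4$ has none, whatever its dimension. The same holds for very general cubic threefolds \cite{EGS}.

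These theorems leave open whether the conclusion holds for \emph{all} smooth hypersurfaces of degree $d\geq 4$. It fails for cubics. Besides the classical rational examples, Voisin \cite{V3} and Colliot-Th\'el\`ene \cite{CT} found many smooth cubics with a decomposition of the diagonal, and Tschinkel and Zhang found stably rational ones (see \cite[\S 1]{BBPZ}). To our knowledge, no smooth hypersurface of degree $d\geq 4$ was known to have one. We give examples in every degree.

\begin{theorem}[Theorems \ref{main}, \ref{quartics} and \ref{fermat}]\label{thmA}
For all $d\geq 3$ and $n\geq 2d-2$, there is a smooth complex hypersurface of degree $d$ and dimension $n$, defined over $\QQ$, which has a decomposition of the diagonal. If $d=4$ or if $d$ is prime, it suffices that $n\geq 2d-4$.
\end{theorem}

The equations are explicit. One may take
$$\sum_{j=1}^{d-1}(u_j^{d-1}v_j+v_j^d)+w^d+g(z_1,\dots,z_r)=0,$$
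where $r\geq 1$ and $g$ is \emph{any} nonsingular form of degree $d$. The smallest example of degree $\geq 4$ is the quartic fourfold
$$u_1^3v_1+v_1^4+u_2^3v_2+v_2^4+u_3^3v_3+v_3^4=0.$$
Thus, in no degree can the obstructions above prove that all smooth hypersurfaces are stably irrational. Moreover, having a decomposition of the diagonal is not a deformation invariant of smooth hypersurfaces of any degree $d\geq 4$ (Corollary~\ref{deformation}). We do not know whether our examples of degree $\geq 4$ are stably rational.

The method also applies to cycles of positive dimension. Grothendieck's generalized Hodge conjecture predicts that the rational middle cohomology of a hypersurface has coniveau $\geq c$ as soon as $n+1\geq cd$. For suitable hypersurfaces, we prove a statement with arbitrary coefficients and with strong coniveau, at the cost of a factor less than $2$ in the bound.

\begin{theorem}[Theorem \ref{main} and Proposition \ref{strong}]\label{thmB}
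Let $d\geq 3$, $c\geq 1$ and $n+1\geq c(2d-1)$. There is a smooth complex hypersurface $X$ of degree $d$ and dimension $n$ such that:
\begin{enumerate}
\item[(i)] $\CH_i(X_L)=\ZZ$ for all $0\le i<c$ and all field extensions $L/\CC$;
\item[(ii)] $\widetilde N^cH^l(X,A)=N^cH^l(X,A)=H^l(X,A)$ for all $l\geq 2c$ and all abelian groups~$A$.
\end{enumerate}
\end{theorem}

With rational coefficients, the vanishing of small Chow groups is known for all hypersurfaces when $n$ is at least of order $d^c/c!$, by Esnault, Levine and Viehweg \cite{ELV}, and for special hypersurfaces in the predicted range, by Voisin \cite{V1}. The content of Theorem \ref{thmB} is the absence of torsion. Already for $c=1$, assertion (i) is false for a very general hypersurface of degree $d\geq 4$.

In positive characteristic, we reach the bound $n+1\geq cd$ itself.

\begin{theorem}[Theorem \ref{charp}]\label{thmC}
Let $d\geq 3$, let $p\equiv d-1 \pmod{d^2}$ be a prime, and let $X$ be the Fermat hypersurface of degree $d$ and dimension $n$ over $\overline{\FF}_p$. If $n+1\geq cd$, then $\CH_i(X_L)=\ZZ$ for all $0\leq i<c$ and all field extensions $L$. Moreover, $X$ has a decomposition of the diagonal if and only if it is Fano.
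\end{theorem}

There are infinitely many such primes, by Dirichlet's theorem. The last assertion is false over $\CC$: the Fermat hypersurface of prime degree $\ell\geq 5$ in $\PP^\ell$ has no decomposition of the diagonal (Theorem \ref{fermat}).

Our proofs rest on the fact that $d$ and $d-1$ are coprime. Let $e$ be one of these two integers, and suppose that the equation of $X$ is unchanged when any one of $ce$ disjoint sets of variables is multiplied by an $e$-th root of unity. We show that the classes of degree zero and dimension $<c$ are then killed by a power of $e$ (Theorem~\ref{key}). The binary form $u^{d-1}v+v^d$ has symmetries of both orders, so that a sum of enough copies of it satisfies the hypothesis for both values of $e$.

Several earlier ideas enter this argument. Killing a Chow group by a relation in a group ring is the method of Inose and Mizukami \cite{IM}. Splitting a character into parts of sum zero goes back to the inductive structure of Fermat varieties found by Shioda and Katsura \cite{SK}. The closest antecedent is the work of Colliot-Th\'el\`ene \cite{CT} on cubic forms with separated variables.

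Section \ref{prelim} relates small Chow groups to strong coniveau, and Section \ref{sums} contains the main argument. It is applied in Section \ref{examples} to prove Theorem \ref{thmB} and the general case of Theorem \ref{thmA}. Section \ref{low} treats quartics and prime degrees, and Section \ref{positive} treats positive characteristic. Section \ref{questions} lists what remains open.

\medskip

\noindent{\bf Conventions}. The field $k$ is algebraically closed, and $L$ denotes an arbitrary field extension of $k$. Hypersurfaces have dimension $n\geq 1$ and degree $d\geq 3$. A form is \emph{nonsingular} if its partial derivatives vanish simultaneously only at the origin. Projective bundles parameterize lines. If $D\subset Y$ is an effective Cartier divisor and $\alpha\in\CH_{i+1}(Y)$, we view $D\cdot\alpha$ as a class in $\CH_i(D)$, as in \cite[\S 2.3]{Fu}.

\section{Chow groups and strong coniveau}\label{prelim}

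\subsection{Classes of degree zero}

Let $X\subset\PP^{n+1}_k$ be a smooth hypersurface, with hyperplane class $h$. Define
$$A_i(X_L):=\ker\big(\deg:\CH_i(X_L)\to\ZZ\big).$$
We call $X$ \emph{$c$-trivial} if $\deg:\CH_i(X_L)\to\ZZ$ is bijective for all $L$ and all $0\leq i<c$. Surjectivity is automatic when $X$ contains a linear space of dimension $c-1$. The hypersurface $X$ is $1$-trivial if and only if it has a decomposition of the diagonal \cite[\S 1]{ACP}. The \emph{torsion order} of $X$ is the order in $A_0(X_{k(X)})$ of the difference between the generic point and a $k$-point \cite{CL}. It equals $1$ exactly when $X$ is $1$-trivial.

We will often use the following standard fact. Let $Y\to S$ be a morphism of schemes of finite type over a field, with $S$ integral. If a class in $\CH_*(Y)$ vanishes on the generic fiber, it is represented by a cycle lying over a proper closed subset of $S$.

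\subsection{Strong coniveau}

Assume that $k=\CC$. Following \cite{BO}, we let $N^cH^l(X,A)$ be the group of classes supported in codimension $\geq c$. Its subgroup $\widetilde N^cH^l(X,A)$ is generated by the Gysin images of classes on smooth projective varieties of dimension $\leq n-c$ mapping to $X$. The next result combines the argument of Bloch and Srinivas \cite{BS} with that of \cite[Proposition~2.6]{BO}.

\begin{proposition}\label{strong}
If a smooth complex hypersurface $X$ is $c$-trivial, then $\widetilde N^cH^l(X,A)=H^l(X,A)$ for all $l\geq 2c$ and all abelian groups $A$.
\end{proposition}

\begin{proof}
Choose $\lambda_i\in\CH_i(X)$ of degree $1$ for $0\le i<c$, and let $p_1,p_2:X\times X\to X$ be the projections. We claim that for $0\leq j\leq c$ one can write
$$[\Delta_X]=\sum_{i<j}\alpha_i\times\lambda_i+\Gamma_j,$$
where $\alpha_i\in\CH^i(X)$ and where $p_1(Z)$ has codimension $\geq j$ for each component $Z$ of $\Gamma_j$. This is clear for $j=0$. Suppose that it holds for some $j<c$, and let $Z$ be a component such that $S:=p_1(Z)$ has codimension exactly $j$. The generic fiber of $Z\to S$ is a $j$-cycle on $X_{\CC(S)}$, hence is rationally equivalent to $a\lambda_j$ for some $a\in\ZZ$. Thus $[Z]-a[S]\times\lambda_j$ is represented by a cycle on $S\times X$ which does not dominate~$S$. This proves the claim for $j+1$.

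Let $\gamma\in H^l(X,A)$ with $l\geq 2c$. As $l\neq 2i$, we have $p_{1*}([\alpha_i\times\lambda_i]\smile p_2^*\gamma)=0$ for $i<c$. Hence $\gamma$ is an integral combination of the classes $p_{1*}([Z]\smile p_2^*\gamma)$, where $Z$ runs over the components of $\Gamma_c$. Choose resolutions $\widetilde Z\to Z$ and $\widetilde S\to p_1(Z)$ such that $p_1$ lifts to a morphism $\widetilde Z\to\widetilde S$. The class $p_{1*}([Z]\smile p_2^*\gamma)$ is a Gysin image from $\widetilde Z$, hence from $\widetilde S$, and $\dim\widetilde S\leq n-c$.
\end{proof}

\section{Sums over roots of unity}\label{sums}

If $H$ is a finite group, we write $N_H:=\sum_{\sigma\in H}\sigma\in\ZZ[H]$. We first compute the action of $N_H$ on small Chow groups for certain diagonal groups $H$ (Proposition~\ref{norm}), and then let $H$ vary (Theorem \ref{key}).

\subsection{Divisors of relative degree one}

\begin{lemma}\label{linear}
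Let $\pi:Q\to P$ be the projectivization of a vector bundle of rank $c+1$ on a variety over a field. Let $W\subset Q$ be an effective Cartier divisor such that $\cO(W)$ has degree $1$ on the fibers of $\pi$. Then the map $\CH_{i+1}(Q)\to\CH_i(W)$ given by $\alpha\mapsto W\cdot\alpha$ is surjective for $i<c$.
\end{lemma}

\begin{proof}
Let $Z\subset W$ be an integral subscheme of dimension $i$, let $S:=\pi(Z)$, and let $\eta$ be the generic point of $S$. We show that $[Z]$ is in the image by induction on $j:=\dim S$. Set
$$\alpha:=c_1(\cO(W))^{c-1-i+j}\cap[\pi^{-1}(S)]\in\CH_{i+1}(\pi^{-1}(S)).$$
The fiber $W_\eta$ is either a hyperplane in $Q_\eta\simeq\PP^c_{\kappa(\eta)}$ or all of $Q_\eta$. In both cases, the class $W\cdot\alpha\in\CH_i(W\cap\pi^{-1}(S))$ restricts on $W_\eta$ to the class of a linear space of dimension $i-j$, which generates $\CH_{i-j}(W_\eta)$. So $[Z]-a\,W\cdot\alpha$ vanishes on $W_\eta$ for some $a\in\ZZ$. This class is then represented by a cycle lying over a proper closed subset of $S$. That cycle is zero if $j=0$, and the induction hypothesis applies to it otherwise.
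\end{proof}

\subsection{Orbit sums}

Let $X=\{f=0\}\subset\PP(V)$ be a smooth hypersurface of degree $d$ and dimension $n$ over $k$. Fix $c\geq 1$ and an integer $e\in\{d-1,d\}$ which is invertible in $k$.

\begin{proposition}\label{norm}
Let $V=V_0\oplus\dots\oplus V_c$ with all $V_j$ nonzero. Let $H=\mu_e^c$ act on $V$, its $j$-th factor acting by scalars on $V_j$ and trivially on the other summands, for $1\leq j\leq c$. Assume that $f$ is $H$-invariant, and let $z\in\CH_i(X_L)$ with $i<c$.
\begin{enumerate}
\item[(i)] If $e=d$, then $N_Hz$ is a multiple of $h^{n-i}$.
\item[(ii)] If $e=d-1$, then $\Lambda_H:=\PP(V_1\oplus\dots\oplus V_c)$ lies in $X$, and $N_Hz$ is the sum of a multiple of $h^{n-i}$ and of a class supported on $(\Lambda_H)_L$.
\end{enumerate}
\end{proposition}

\begin{proof}
Each monomial of $f$ has degree divisible by $e$ in the variables of $V_j$, for $1\leq j\leq c$. Since $2e>d$, at most one of these $c$ degrees is nonzero, and it then equals $e$. For $x_j\in V_j$ and scalars $t_j$, we may therefore write
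\begin{equation}\label{shape}
f(t_0x_0+\dots+t_cx_c)=t_0^{d-e}\Big(t_0^ef_0(x_0)+\sum_{j=1}^ct_j^ef_j(x_0,x_j)\Big),
\end{equation}
where $f_0$ has degree $d$, and $f_j$ has bidegree $(d-e,e)$ for $j\geq 1$. In particular, $\Lambda_H\subset X$ if $e=d-1$.

Let $P:=\PP(V_0)\times\dots\times\PP(V_c)$, with tautological line bundles $\cL_j\subset V_j\otimes\cO_P$. Consider the two projective bundles
$$Q:=\PP(\cL_0\oplus\dots\oplus\cL_c)\quad\text{and}\quad Q':=\PP(\cL_0^{\otimes e}\oplus\dots\oplus\cL_c^{\otimes e})$$
over $P$, with fiber coordinates $t_j$ and $s_j$ respectively. The group $H$ acts on $Q$ by scaling $t_1,\dots,t_c$, and the natural morphism $b:Q\to\PP(V)$ is equivariant. The morphism $q:Q\to Q'$ given by $s_j=t_j^e$ is the quotient by $H$. It is finite and flat of degree $|H|$.

The expression $\sum_{j=0}^cs_jf_j$ is a nonzero section of $\cO_{Q'}(1)\otimes\cL_0^{\otimes(e-d)}$. Let $W\subset Q'$ be its divisor, and set $\widetilde W:=q^*W$ and $D:=\{t_0=0\}\subset Q$. Then $b(D)=\Lambda_H$, and (\ref{shape}) is the equality of divisors
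\begin{equation}\label{pullback}
b^*X=\widetilde W+(d-e)D.
\end{equation}

We now extend scalars to $L$ and drop it from the notation. Every point of $\PP(V)$ lifts to a point of $Q$ with the same residue field: take for $\cL_j$ the line spanned by its $j$-th component, or any line if that component vanishes. Hence $z$ is the pushforward of a cycle on $b^{-1}(X)$. When $e=d-1$, the components of this cycle that lie in $D$ contribute to $N_Hz$ a class supported on $\Lambda_H$. So we may assume that $z=b_*y$ for an $i$-cycle $y$ on $\widetilde W$.

We have $N_Hy=q^*q_*y$ as cycles. Indeed, both sides are $H$-invariant and push forward to $|H|\,q_*y$, and $q_*$ is injective on invariant cycles because $H$ is transitive on the fibers of $q$. By Lemma \ref{linear}, $q_*y=W\cdot\alpha$ in $\CH_i(W)$ for some $\alpha\in\CH_{i+1}(Q')$. Setting $\beta:=q^*\alpha$, we get $N_Hy=\widetilde W\cdot\beta$ in $\CH_i(\widetilde W)$. The projection formula \cite[Proposition 2.3]{Fu} and (\ref{pullback}) now give
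$$N_Hz=X\cdot b_*\beta-(d-e)\,b_*(D\cdot\beta)\quad\text{in }\CH_i(X),$$
the last term being absent if $e=d$. The class $b_*\beta\in\CH_{i+1}(\PP(V))$ is a multiple of the class of a linear space, so that $X\cdot b_*\beta$ is a multiple of $h^{n-i}$. The class $b_*(D\cdot\beta)$ is supported on $\Lambda_H$.
\end{proof}

\subsection{Enough subgroups}

The following lemma is an integral form of the method of \cite{IM}.

\begin{lemma}\label{groupring}
Let $G$ be a finite abelian group, and let $H_1,\dots,H_s$ be subgroups such that every character $G\to\CC^*$ is trivial on one of them. A $G$-module killed by all the $N_{H_j}$ is killed by $\prod_j|H_j|$.
\end{lemma}

\begin{proof}
Every character vanishes on $\prod_j(|H_j|-N_{H_j})\in\ZZ[G]$, so this element is zero. It acts on the module as multiplication by $\prod_j|H_j|$.
\end{proof}

\begin{theorem}\label{key}
Let $X=\{f=0\}\subset\PP(V)$ be a smooth hypersurface of degree $d$, and let $e\in\{d-1,d\}$ be invertible in $k$. Let $V=U_0\oplus U_1\oplus\dots\oplus U_{ce}$ with all $U_a$ nonzero. Assume that $f$ is invariant under the group $G=\mu_e^{ce}$, whose $a$-th factor scales $U_a$ for $1\leq a\leq ce$. Then a power of $e$ kills $A_i(X_L)$ for all $i<c$ and all $L$.
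\end{theorem}

\begin{proof}
A character $\chi$ of $G$ is given by a sequence $(\chi_1,\dots,\chi_{ce})$ in $\ZZ/e$. Cut it into $c$ runs of length $e$. Two of the $e+1$ partial sums of a run coincide, so each run contains a nonempty subsequence of sum zero. We obtain disjoint nonempty sets $I_1,\dots,I_c\subset\{1,\dots,ce\}$ with $\sum_{a\in I_j}\chi_a=0$.

Set $V_j:=\bigoplus_{a\in I_j}U_a$ for $1\leq j\leq c$. Let $V_0$ be the sum of the remaining $U_a$. It contains $U_0$, hence is nonzero. The group $H=\mu_e^c$ of Proposition \ref{norm} is then a subgroup of $G$ on which $\chi$ is trivial. By Lemma \ref{groupring}, it remains to show that $N_Hz=0$ for all $z\in A_i(X_L)$.

If $e=d$, then $N_Hz$ is a multiple of $h^{n-i}$ and has degree zero, so it vanishes.

Suppose that $e=d-1$. As $e$ does not divide $d$, the linear space $\Lambda:=\PP(U_1\oplus\dots\oplus U_{ce})$ lies in $X$. It contains $\Lambda_H$, and $\dim\Lambda\geq ce-1\geq c\geq i+1$. Let $\lambda\in\CH_i(X_L)$ be the class of an $i$-dimensional linear subspace of $\Lambda$. Computing $h^{n-i}=X\cdot[\PP^{i+1}]$ with a linear subspace $\PP^{i+1}\subset\Lambda$ gives $h^{n-i}=d\lambda$. By Proposition \ref{norm} (ii), $N_Hz$ is thus a multiple of $\lambda$. It has degree zero, so it vanishes.
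\end{proof}

\begin{corollary}\label{fermatpower}
Let $X$ be the Fermat hypersurface of degree $d$ and dimension $n$, with $d$ invertible in $k$. If $n+1\geq cd$, then a power of $d$ kills $A_i(X_L)$ for all $i<c$ and all $L$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{key} with $e=d$, taking for $U_1,\dots,U_{cd}$ the first $cd$ of the $n+2$ coordinate axes.
\end{proof}

\section{Examples in every degree}\label{examples}

\begin{theorem}\label{main}
Let $d\geq 3$ and $c\geq 1$, with $d(d-1)$ invertible in $k$. Let $g$ be a nonsingular form of degree $d$ in $r\geq 1$ variables. Then the equation
\begin{equation}\label{equation}
\sum_{j=1}^{c(d-1)}(u_j^{d-1}v_j+v_j^d)+\sum_{j=1}^cw_j^d+g(z_1,\dots,z_r)=0
\end{equation}
defines a smooth $c$-trivial hypersurface $X$ of dimension $c(2d-1)+r-2$.
\end{theorem}

\begin{proof}
The partial derivatives of $u^{d-1}v+v^d$ are $(d-1)u^{d-2}v$ and $u^{d-1}+dv^{d-1}$, so this form is nonsingular. A sum of nonsingular forms in disjoint sets of variables is nonsingular. Hence $X$ is smooth.

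We apply Theorem \ref{key} twice. First take $e=d-1$, and let $U_1,\dots,U_{c(d-1)}$ be the $u_j$-axes. Then take $e=d$, and let $U_1,\dots,U_{cd}$ be the $c(d-1)$ planes with coordinates $(u_j,v_j)$ and the $c$ axes with coordinates $w_j$. In both cases, $U_0$ is spanned by the remaining coordinate axes, and it is nonzero since $r\geq 1$. For $i<c$, the group $A_i(X_L)$ is thus killed by a power of $d-1$ and by a power of $d$, so it is zero. The degree map is surjective because $X$ contains the linear space spanned by the $u_j$-axes.
\end{proof}

Taking $g=z_1^d+\dots+z_r^d$ and applying Proposition \ref{strong} proves Theorem \ref{thmB}. The case $c=1$ is the first assertion of Theorem \ref{thmA}.

\begin{corollary}\label{section}
Every smooth complex hypersurface of degree $d$ is a linear section, of codimension $2d-1$, of a smooth hypersurface with a decomposition of the diagonal.
\end{corollary}

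\begin{proof}
Take $c=1$ in (\ref{equation}), and let $g$ be the equation of the given hypersurface.
\end{proof}

\begin{corollary}\label{deformation}
Let $d\geq 4$ and $n\geq 2d-2$. In the family of smooth complex hypersurfaces of degree $d$ and dimension $n$, some members have a decomposition of the diagonal and some do not.
\end{corollary}

\begin{proof}
A very general member has none, by \cite[Theorem 1.1]{BBPZ} if $d=4$ and by \cite[Theorem 4.1]{Ho} if $d\geq 5$. Now apply Theorem \ref{main}.
\end{proof}

\begin{remark}
For $c=1$, the form $g$ has $\binom{n+2-d}{d}$ coefficients, while a general equation has $\binom{n+1+d}{d}$. For fixed $d$, the ratio of these numbers tends to $1$ as $n$ grows.
\end{remark}

\begin{remark}
By Griffiths' description of the Hodge numbers of a hypersurface, $H^{n-c+1,c-1}(X)\neq 0$ when $2c\leq n$ and $n+1<cd$. So the bound in Theorem~\ref{thmB} cannot be lowered below $n+1\geq cd$.
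\end{remark}

\section{Low-dimensional examples}\label{low}

In this section $k=\CC$. We complete the proof of Theorem \ref{thmA} by replacing one of the two uses of Theorem \ref{key} with an argument that needs fewer variables.

\subsection{Quartics}

\begin{lemma}\label{quotient}
If a finite group $H$ acts faithfully on a smooth hypersurface $X$ and $X/H$ is rational, then $N_H$ kills $A_0(X_L)$ for all $L$.
\end{lemma}

\begin{proof}
There are dense open subsets $U\subset X$ and $U'\subset\PP^n$, with $U$ stable under $H$, and an $H$-torsor $\pi:U\to U'$. Let $\Gamma\subset\PP^n\times X$ be the closure of the transposed graph of $\pi$. As $\pi$ is finite, $\Gamma$ coincides with this graph over $U'$. By Chow's moving lemma, any class in $A_0(X_L)$ is represented by a cycle $z$ supported on $U_L$. Then $N_Hz=\pi^*\pi_*z=\Gamma_*(\pi_*z)$ in $\CH_0(X_L)$. This class vanishes because $\pi_*z$ has degree zero on $\PP^n_L$.
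\end{proof}

\begin{proposition}\label{binary}
Let $X$ be a smooth quartic with equation
$$f_1(x_1,y_1)+f_2(x_2,y_2)+f_3(x_3,y_3)+g(z_1,\dots,z_r)=0,$$
where $r\geq 0$. Then a power of $2$ kills $A_0(X_L)$ for all $L$.
\end{proposition}

\begin{proof}
Each $f_j$ has distinct roots. After a linear change of variables, we may assume that $f_j=x_j^4+2a_jx_j^2y_j^2+y_j^4$. Let $s_j$ multiply $(x_j,y_j)$ by $\sqrt{-1}$, and let $\rho_j$ change the sign of $y_j$. Then $\rho_js_j^2$ changes the sign of $x_j$. These six transformations generate an abelian $2$-group $G$ that preserves the equation. By Lemma \ref{groupring}, it suffices to find, in the kernel of each character $\chi$ of $G$, a subgroup $H$ such that $N_H$ kills $A_0(X_L)$.

If $\chi(s_j)=1$ for some $j$, take $H=\langle s_j\rangle$. If $\chi(s_j)=\chi(s_{j'})=-1$ for some $j\neq j'$, take $H=\langle s_js_{j'}\rangle$. In both cases, Proposition \ref{norm} (i) applies with $c=1$.

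Otherwise, at least two of the $\chi(s_j)$ have order $4$, say those with $j=1,2$. For these $j$ we have $\chi(\rho_js_j^2)=-\chi(\rho_j)$, so $\chi$ is trivial on one of the two sign changes. Exchanging $x_j$ and $y_j$ if needed, we may assume that $\chi$ is trivial on $H:=\langle\rho_1,\rho_2\rangle$. Work in the chart $x_1=1$. The field $\CC(X)^H$ is generated by $Y_1:=y_1^2+a_1x_1^2$, by $Y_2:=y_2^2+a_2x_2^2$, and by the $n-1$ affine coordinates other than $y_1$ and $y_2$. The equation of $X$ reads
$$(Y_1+\sqrt{-1}\,Y_2)(Y_1-\sqrt{-1}\,Y_2)=\varphi,$$
where $\varphi$ is a polynomial in those $n-1$ coordinates. The function $Y_1+\sqrt{-1}\,Y_2$ is nonzero on $X$, so it generates $\CC(X)^H$ together with them. Thus $X/H$ is rational, and Lemma \ref{quotient} applies.
\end{proof}

\begin{theorem}\label{quartics}
Let $g$ be a nonsingular quartic form in $r\geq 0$ variables. The smooth quartic of dimension $r+4$ with equation
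$$u_1^3v_1+v_1^4+u_2^3v_2+v_2^4+u_3^3v_3+v_3^4+g(z_1,\dots,z_r)=0$$
has a decomposition of the diagonal.
\end{theorem}

\begin{proof}
The group $A_0(X_L)$ is killed by a power of $2$, by Proposition \ref{binary}. It is killed by a power of $3$, by Theorem \ref{key} applied to the three $u_j$-axes with $c=1$ and $e=3$.
\end{proof}

\subsection{Fermat hypersurfaces of prime degree}

Part (i) of the next lemma is Roitman's classical bound (see \cite{CL}). Part (ii) has the same proof.

\begin{lemma}\label{lines}
Let $X=\{f=0\}$ be a smooth hypersurface of degree $d$ and dimension $n$.
\begin{enumerate}
\item[(i)] If $d\leq n+1$, then $d!$ kills $A_0(X_L)$ for all $L$.
\item[(ii)] If $X$ contains a linear space $\Lambda$ of dimension $d-2$, then $(d-1)!$ kills $A_0(X_L)$ for all $L$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set $e:=d$ in case (i) and $e:=d-1$ in case (ii). Fix $o\in X(\CC)$, lying on $\Lambda$ in case (ii). By pushing forward from the residue fields of closed points, it suffices to prove that
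\begin{equation}\label{point}
e!\,[x]=(e-1)!\,\big(h^n-(d-e)[o]\big)\quad\text{in }\CH_0(X_K)
\end{equation}
for every field $K\supset\CC$ and every $x\in X(K)$. In case (ii) we have $h^n=d[o]$, as $\Lambda$ contains a line, so (\ref{point}) holds if $x\in\Lambda$. We exclude this case.

Choose a linear space $\Pi\subset\PP^{n+1}_K$ of dimension $e-1$ that does not contain $x$, with $\Pi=\Lambda_K$ in case (ii). For $y\in\Pi$, we have $f(sx+ty)=\sum_{j=1}^es^{d-j}t^jf_j(y)$, where $f_j$ has degree $j$. The locus $\{f_1=\dots=f_{e-1}=0\}\subset\Pi$ supports a zero-cycle of degree $(e-1)!$. Let $y$ be a closed point of this locus. Over its residue field, $f$ restricts to $s^{d-e}t^ef_e(y)$ on the line $\overline{xy}$. Whether or not $f_e(y)$ vanishes, we get
$$h^n=X\cdot[\overline{xy}]=e[x]+(d-e)[o],$$
using that $y\in\Lambda$ in case (ii). Pushing these relations forward to $X_K$ and summing over the zero-cycle gives (\ref{point}).
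\end{proof}

To show that a decomposition may fail to exist, we use two known results.

(a) Let $k'$ be algebraically closed of characteristic $\ell\geq 5$. Let $F$ be a form of degree $\ell$ on $\PP^{\ell-1}_{k'}$ whose critical points are all nondegenerate. Then $Y=\{y^\ell=F\}\subset\PP^\ell_{k'}$ has a resolution $Y'\to Y$ which induces an isomorphism on $\CH_0$ over every field extension, and $H^0(Y',\Omega^{\ell-2}_{Y'})\neq 0$. The differential form is Koll\'ar's \cite{Ko}; for the resolution, see \cite{CP2} or \cite[\S 4]{Ok}.

(b) Let $\mathcal X$ be flat and proper, with geometrically integral fibers, over a discrete valuation ring with algebraically closed residue field. Assume that its special fiber has a resolution $Y'$ inducing an isomorphism on $\CH_0$ over every field extension. If the geometric generic fiber is smooth and has a decomposition of the diagonal, then $H^0(Y',\Omega^j_{Y'})=0$ for all $j>0$. See \cite[Lemma 2.2 and Theorem 2.3]{To}, which builds on \cite{CP1}.

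\begin{theorem}\label{fermat}
Let $\ell$ be an odd prime, and let $X$ be the complex Fermat hypersurface of degree $\ell$ and dimension $n\geq\ell-1$. The torsion order of $X$ divides $\ell$. It equals $1$ if $n\geq 2\ell-4$. It equals $\ell$ if $n=\ell-1$ and $\ell\geq 5$.
\end{theorem}

\begin{proof}
The torsion order divides a power of $\ell$ by Corollary \ref{fermatpower}, and it divides $\ell!$ by Lemma \ref{lines} (i). So it divides $\ell$. The hypersurface $X$ contains a linear space of dimension $\lfloor n/2\rfloor$. If $n\geq 2\ell-4$, the torsion order therefore also divides $(\ell-1)!$ by Lemma \ref{lines} (ii), hence equals $1$.

Let $n=\ell-1$ and $\ell\geq 5$. Write
$$x_0^\ell+\dots+x_\ell^\ell=s^\ell-\ell\,C(x),\quad\text{with }s=x_0+\dots+x_\ell\text{ and }C\in\ZZ[x_0,\dots,x_\ell].$$
Let $R:=W(\overline{\FF}_\ell)[\varpi]$ with $\varpi^\ell=\ell$. Substituting $s=\varpi y$ and dividing by $\ell$ gives a flat model of the Fermat hypersurface over $R$, with equation
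$$y^\ell=C(\varpi y-x_1-\dots-x_\ell,x_1,\dots,x_\ell).$$
Its special fiber is $\{y^\ell=F\}$, where $F$ is the reduction of $C$ restricted to the hyperplane $\{s=0\}\simeq\PP^{\ell-1}$.

On this hyperplane, $dF=-\sum x_j^{\ell-1}dx_j$. At a critical point $x$, the $x_j^{\ell-1}$ are thus all equal, and we may scale $x$ so that they equal $1$. The Hessian at $x$ is the restriction to the hyperplane of the nondegenerate bilinear form $\sum x_j^{-1}\xi_j\xi_j'$. For this form, the hyperplane is $x^\perp$, so the radical of the restriction is the line spanned by $x$. Hence the critical points of $F$ on $\PP^{\ell-1}$ are nondegenerate. In particular, the special fiber has isolated singularities, so it is integral.

By (a) and (b), the geometric generic fiber has no decomposition of the diagonal. For a variety defined over $\QQ$, this property does not depend on the choice of an algebraically closed field of characteristic zero. So the torsion order of $X$ is $\ell$.
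\end{proof}

\section{Positive characteristic}\label{positive}

Let $k$ have characteristic $p>0$. Shioda \cite{Sh} observed that Fermat hypersurfaces of degree $p+1$ simplify after an inseparable base change. This observation takes the place of the symmetries of order $d-1$.

\begin{lemma}\label{hermitian}
Let $Y$ be the Fermat hypersurface of degree $p+1$ and dimension $n$ over $k$, and let $0\leq i<\lfloor n/2\rfloor$. Then the $\ZZ[1/p]$-module $\CH_i(Y_L)[1/p]$ is generated by one element, for all $L$.
\end{lemma}

\begin{proof}
Set $m:=\lfloor n/2\rfloor$, and let $\Lambda\subset Y$ be a linear space of dimension $m$. Choose coordinates $(x_0,\dots,x_m,y_0,\dots,y_{n-m})$ with $\Lambda=\{y=0\}$. The equation of $Y$ is a sum of terms $z^p\cdot z$, with $z$ a linear form, and it vanishes on $\Lambda$. It therefore reads
$$\sum_{j=0}^m a_j(y)\,x_j^p+\sum_{j=0}^mb_j(y)\,x_j+g(y)=0.$$
Consider a fiber of the projection $Y_L-\Lambda_L\to\PP^{n-m}_L$ over any point of the scheme $\PP^{n-m}_L$. Over the perfect closure of the residue field, this fiber is defined in $\Aff^{m+1}$ by an equation
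$$A(x)^p+B(x)+C=0,$$
where $A$ and $B$ are linear forms and $C$ is a constant. If $A$ and $B$ are independent, we may solve for $B$, and the fiber is $\Aff^m$. If they are dependent, the equation involves at most one coordinate, and the fiber is $T\times\Aff^m$ for a closed subscheme $T\subset\Aff^1$. In both cases, its Chow groups vanish in dimension $<m$.

A class that vanishes after a purely inseparable field extension is killed by a power of $p$. So the Chow groups of every fiber vanish in dimension $<m$ after inverting $p$. By induction on the dimension of the image of a cycle in $\PP^{n-m}_L$, we deduce that $\CH_i(Y_L-\Lambda_L)[1/p]=0$. Hence $\CH_i(\Lambda_L)[1/p]\to\CH_i(Y_L)[1/p]$ is surjective.
\end{proof}

\begin{theorem}\label{charp}
Let $d\geq 3$, and assume that $p+1=rd$ with $r$ prime to $d$. Let $X$ be the Fermat hypersurface of degree $d$ and dimension $n$ over $k$. If $n+1\geq cd$, then $X$ is $c$-trivial. Moreover, $X$ has a decomposition of the diagonal if and only if $d\leq n+1$.
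\end{theorem}

\begin{proof}
Assume that $n+1\geq cd$, and let $0\le i<c$. Then $n\geq 3c-1\geq 2c$. So $X$ contains a linear space of dimension $c$, and Lemma \ref{hermitian} applies to $i$. Raising the coordinates to the $r$-th power defines a finite flat morphism $\phi:Y\to X$ of degree $r^{n+1}$. Since $\phi_*\phi^*$ is multiplication by $r^{n+1}$, the $\ZZ[1/pr]$-module $\CH_i(X_L)[1/pr]$ is a quotient of $\CH_i(Y_L)[1/pr]$, hence is generated by one element. The degree map on it is nonzero, hence injective. Thus $A_i(X_L)[1/pr]=0$.

By Corollary \ref{fermatpower}, $A_i(X_L)$ is also killed by a power of $d$. As $d$ is prime to $pr$, this group is zero, and $X$ is $c$-trivial.

Taking $c=1$ gives a decomposition of the diagonal if $d\leq n+1$. If $d\geq n+2$, then $H^0(X,\Omega^n_X)\neq 0$, and there is none by \cite[Lemma 2.2]{To}.
\end{proof}

The hypothesis on $p$ holds when $p\equiv d-1\pmod{d^2}$, which proves Theorem~\ref{thmC}.

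\begin{remark}
Let $\ell\geq 5$ be prime. By Theorems \ref{fermat} and \ref{charp}, the Fermat hypersurface of degree $\ell$ in $\PP^\ell$ has no decomposition of the diagonal over $\overline{\QQ}$, but has one over $\overline{\FF}_p$ for a set of primes $p$ of positive density.
\end{remark}

\section{Further questions}\label{questions}

\subsection{Stable rationality}
Is one of the hypersurfaces (\ref{equation}) with $d\geq 4$ stably rational, or at least retract rational? The quartic fourfold of Theorem \ref{quartics} is the natural first case.

\subsection{The remaining Fano range}
Let $d\geq 4$ and $d-1\leq n<2d-4$. Does some smooth complex hypersurface of degree $d$ and dimension $n$ have a decomposition of the diagonal? We do not know the answer for quartic threefolds. The cases $n=2d-4$ and $n=2d-3$ also remain open when $d>4$ is composite.

\subsection{Fermat hypersurfaces of composite degree}
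Does the complex Fermat hypersurface of composite degree $d$ have a decomposition of the diagonal when its dimension is large? By Corollary \ref{fermatpower}, only the primes dividing $d$ matter.

\subsection{The Hodge bound}
If $n+1\geq cd$, is there a smooth complex hypersurface of degree $d$ and dimension $n$ with $\widetilde N^cH^n(X,\ZZ)=H^n(X,\ZZ)$?

\end{document}
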